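# An h-principle for partially hyperbolic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which closed $n$-manifolds, and which isotopy classes, carry partially hyperbolic diffeomorphisms with strong bundles of ranks $s$ and $u$, whenever $n\ge 100(s+u)$. The only obstruction is the obvious one: the tangent bundle must have a splitting with these ranks that is invariant up to homotopy. The result is $C^0$-dense and respects volume. It gives partially hyperbolic and stably ergodic diffeomorphisms of spheres, and partially hyperbolic diffeomorphisms of tori isotopic to the identity. It also gives robustly dynamically incoherent ones isotopic to Anosov automorphisms, which answers a question of Fisher, Potrie and Sambarino in the negative.

## 1. Introduction

Throughout, $M$ is a closed connected Riemannian $n$-manifold, and smooth means $C^\infty$. A *splitting of type $(s,u)$* is a continuous decomposition $TM=E^s\oplus E^c\oplus E^u$ with $\operatorname{rank}E^s=s$ and $\operatorname{rank}E^u=u$. We take $u\ge1$ and $s\ge0$, and write $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$.

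A diffeomorphism $f$ is *partially hyperbolic* if $Df$ preserves such a splitting and, for some metric, all unit vectors $v^\sigma\in E^\sigma_x$ satisfy
$$|Df\,v^s|<\min(1,|Df\,v^c|),\qquad \max(1,|Df\,v^c|)<|Df\,v^u|.$$
It is *absolutely* partially hyperbolic if these inequalities also hold for vectors based at different points. It is *dynamically coherent* if $E^{cs}$ and $E^{cu}$ are tangent to invariant foliations.

The classification problem asks which manifolds and isotopy classes carry such maps, and whether the maps resemble algebraic models [Wi, HP, Po2].

### Previous results

In dimension three, with three nontrivial bundles, there are strong restrictions. Burago and Ivanov [BI] proved that $S^3$ carries no example, and that on $\mathbb T^3$ the action on homology is partially hyperbolic. Potrie [Po1] proved that examples on $\mathbb T^3$ isotopic to Anosov maps are coherent.

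Fisher, Potrie and Sambarino [FPS] studied the space $\mathrm{PH}_A(\mathbb T^n)$ of partially hyperbolic diffeomorphisms that are isotopic to an Anosov automorphism $A$ and have the same type as a given partially hyperbolic splitting of $A$. They proved coherence on a union $\mathrm{PH}^0_A$ of connected components, and leaf conjugacy to $A$ on the component of $A$. Their Question 1 asks whether $\mathrm{PH}^0_A=\mathrm{PH}_A$, and they expected a positive answer. The later extensions [Pi, PS] keep a connectedness hypothesis. Incoherent examples are known in other isotopy classes and on other manifolds [BW, RRU, BGHP].

On the existence side, Gogolev, Ontaneda and Rodriguez Hertz [GORH] constructed a simply connected example in each dimension at least six, using torus bundles, and raised the question for $S^7$. The known mechanisms, listed in [Po2, §3], require special structure on the manifold. To my knowledge, no sphere was known to carry a partially hyperbolic or a stably ergodic diffeomorphism, and no partially hyperbolic diffeomorphism of a torus was known to be isotopic to the identity.

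### New results

An *$\eta$-isotopy* of an open set $\Omega$ is a path $h_t$, $0\le t\le1$, of smooth volume-preserving diffeomorphisms with $h_0=\mathrm{id}$, all supported in one compact subset of $\Omega$ and moving every point by less than $\eta$.

**Theorem A.** *Let $n\ge100(s+u)$. Let $f_0$ be a smooth diffeomorphism of $M$, and let $\mathcal E$ be a splitting of type $(s,u)$ such that $f_{0*}\mathcal E$ is homotopic to $\mathcal E$ through splittings. For every $\eta>0$ there is an $\eta$-isotopy $g_t$ of $M$ such that $f=g_1\circ f_0$ is absolutely partially hyperbolic, with splitting homotopic to $\mathcal E$.*

*Moreover, for every diffeomorphism $C^1$-close to $f$, none of $E^{cs}$, $E^c$ and (if $s\ge1$) $E^{cu}$ is tangent to a foliation.*

The hypothesis on $f_0$ is invariant under isotopy through diffeomorphisms, and it holds for every partially hyperbolic map. So the existence problem is solved in this range.

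**Corollary B.** *Let $n\ge100(s+u)$. An isotopy class contains a partially hyperbolic diffeomorphism of type $(s,u)$ if and only if it fixes a homotopy class of splittings of that type. In particular, $M$ carries such a diffeomorphism if and only if $TM$ has such a splitting.*

**Corollary C.**

1. *For $n\ge200$, the sphere $S^n$ carries a partially hyperbolic diffeomorphism with three nontrivial bundles if and only if $n\equiv3\pmod4$.*
2. *If $n\ge200$ and $M$ has two pointwise independent vector fields, then $M$ carries a stably ergodic volume-preserving $C^2$ diffeomorphism isotopic to the identity. This applies to every orientable $M$ with $n\ge200$ and $n\equiv3\pmod4$.*
3. *For $n\ge100$, $M$ carries a partially hyperbolic diffeomorphism of type $(0,1)$ if and only if $\chi(M)=0$.*

*Proof.* Apply Theorem A with $f_0=\mathrm{id}$, so that $f$ preserves volume. Closed orientable manifolds of dimension $3\bmod4$ have two independent vector fields [Th]. For other $n$, the bundle $TS^n$ has no subbundle of rank between $2$ and $n-2$ [St, §27]. This gives (1). For (2), stable ergodicity is $C^1$-dense among volume-preserving $C^2$ partially hyperbolic diffeomorphisms with $s,u\ge1$ [ACW, Theorem A]. For (3), a line field exists exactly when $\chi(M)=0$. ∎

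**Corollary D.** *Let $n\ge100(s+u)$. Every $A\in GL(n,\mathbb Z)$, including the identity, is a $C^0$-limit of volume-preserving, absolutely partially hyperbolic, robustly incoherent diffeomorphisms of $\mathbb T^n$ of type $(s,u)$ isotopic to $A$. If $A$ is Anosov and partially hyperbolic of type $(s,u)$, then $\mathrm{PH}^0_A\ne\mathrm{PH}_A$, and $\mathrm{PH}_A$ is disconnected.*

*Proof.* The space of splittings of $\mathbb R^n$ of a given type is connected, so Theorem A applies to any constant splitting. All elements of $\mathrm{PH}^0_A$ are coherent by [FPS, Theorem A]. ∎

Thus the path hypothesis in the main theorem of [FPS] cannot be removed. The constant $100$ is not optimized. The method needs a large center bundle, and it does not decide the case of $S^7$.

### The method

We embed in $M$ many small copies of $\Sigma\times\mathbb R^{n-\dim\Sigma}$, where $\Sigma$ carries a partially hyperbolic flow. On each copy we run the flow for a long time, slowing down to the identity near the edge. We compose finitely many layers of such maps, arranged so that every orbit runs for the full time in most layers. The composition is partially hyperbolic if the bundles leaving each layer are transverse to those entering the next, and those leaving the last layer are transverse to those entering the first.

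The main new step is that, for sufficiently *nonintegrable* bundles, this transversality can be arranged by a $C^0$-small isotopy whenever homotopy theory allows it.

Several ingredients have precedents. Composing along transversalities is the idea of [BGHP]. The model is a variant of the Borel–Smale automorphism [Sm], whose incoherence was observed by Wilkinson (see [BW]). The corrugations descend from Nash's twist and Gromov's convex integration [Gr]. For maps transverse to nonintegrable distributions, see [Gr, Bh]. The covering lemma is a dynamical version of the Kolmogorov–Ostrand covers [Os].

## 2. Corrugating two forms at once

A *distribution* is a continuous subbundle of the tangent bundle. Closeness and convergence of distributions are uniform. We write $h^*=(h^{-1})_*$.

The limiting distributions that arise below are not smooth, but they have the following regularity.

**Definition.** A continuous form or distribution $\sigma$ is *tame* if there is a bounded upper semicontinuous function $\delta$ with values in $\mathbb Z_{\ge0}$, called a *depth*, with the following property. Each point $x$ has a neighborhood carrying a smooth form or distribution $\sigma_x$ such that
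$$d(\sigma(y),\sigma_x(y))\le C_p\operatorname{dist}\big(y,\{\delta\ge\delta(x)\}\big)^p\qquad\text{for every }p\ge1 .$$

Smooth objects are tame, and diffeomorphisms preserve tameness. A tame $\sigma$ is differentiable at each point $x$, with the same 1-jet as $\sigma_x$.

Locally, a tame distribution $D$ is the kernel of a tame surjective vector-valued 1-form $\beta$. Its *curvature forms* at $x$ are the 2-forms $\lambda\circ d\beta|_{D_x}$, where $\lambda$ ranges over nonzero linear functionals. This set of forms does not depend on $\beta$. We say that $D$ has *curvature rank* at least $r$, or exactly $r$, if this is true of all its curvature forms at all points. The condition is vacuous for the whole tangent bundle.

A pair $(A,B)$ of tame distributions satisfies **(R)** if one of the following holds:

- $A$ is the whole tangent bundle, and $B$ has curvature rank at least $4$;
- $A$ has corank $u$ and curvature rank exactly $4$, and $B$ has curvature rank at least $2u+8$.

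Condition (R) is preserved when either distribution alone is moved by a diffeomorphism.

**Lemma 1.** *Let $O\subset\mathbb R^n$ be open, with Lebesgue measure, and put $\theta=x_1$. Let $\alpha,\beta$ be tame vector-valued 1-forms on $O$ such that $(\alpha,\beta,d\theta)$ is everywhere surjective and $(\ker\alpha,\ker\beta)$ satisfies (R). Let $a$ be a continuous compactly supported function with values in the target of $\beta$. For every $\eta>0$ there is an $\eta$-isotopy $k_t$ of $O$ such that, pointwise,*
$$|k_1^*\beta-\beta-a\,d\theta|<\eta,\qquad |k_t^*\beta-\beta|<|a|+\eta,\qquad |k_{1*}\alpha-\alpha|<\eta .$$

In the first case of (R), the form $\alpha$ is absent. Note that $\beta$ is pulled back, while $\alpha$ is pushed forward.

*Proof.* Put $\omega=(\alpha,\beta)$ and $H=\ker\omega\cap\ker d\theta$.

**Step 1: linear algebra.** At each point, the image of $d\omega$ on $\Lambda^2H$ contains every vector of the form $(0,b)$. Otherwise $(\lambda\, d\beta+\mu\, d\alpha)|_H=0$ for some functionals $\lambda\ne0$ and $\mu$. Restriction to a subspace of codimension $c$ lowers the rank of a 2-form by at most $2c$. In the first case of (R), $\lambda\,d\beta|_H$ therefore has rank at least $2$. In the second case it has rank at least $2u+8-2(u+1)=6$, whereas $\mu\,d\alpha|_H$ has rank at most $4$. Both cases give a contradiction.

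**Step 2: the deepest points.** Assume $a\not\equiv0$. We use induction on
$$j=\max_{\operatorname{supp}a}(\delta_\alpha+\delta_\beta),$$
where $\delta_\alpha,\delta_\beta$ are depths. Put
$$Z=\{(x,y)\in O\times O:\delta_\alpha(x)+\delta_\beta(y)\ge j\},\qquad r(x)=\operatorname{dist}((x,x),Z).$$
The set $Z$ is relatively closed, and $P=\operatorname{supp}a\cap\{r=0\}$ is compact.

Let $p\in P$. By upper semicontinuity, every $(x,y)\in Z$ near $(p,p)$ satisfies $\delta_\alpha(x)=\delta_\alpha(p)$ and $\delta_\beta(y)=\delta_\beta(p)$. Hence the smooth approximants at $p$ differ from $\omega$ by $O(r^{300})$ near $p$. A partition of unity gives a smooth form $\bar\omega=(\bar\alpha,\bar\beta)$ on a neighborhood $O'\Subset O$ of $P$ with
$$|\omega-\bar\omega|\le Cr^{300}.\tag{1}$$
The two forms have the same 1-jet along $P$. Shrinking $O'$, we may assume that $(\bar\omega,d\theta)$ is surjective.

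Fix a small $\eta_1>0$. By Step 1 and a partition of unity, there are finitely many smooth compactly supported sections $V_l,V_l'$ ($l=1,2,\dots$) of $\ker\bar\omega\cap\ker d\theta$ such that
$$\bar q:=\tfrac12\sum_l d\bar\omega(V_l,V_l')\quad\text{satisfies}\quad|\bar q-(0,a)|<\eta_1$$
on a neighborhood $O''\Subset O'$ of $P$.

Introduce an angle $\phi\in S^1$, and denote $\phi$-derivatives by dots. Set
$$v=\sum_l l^{-1/2}\big(\cos(l\phi)V_l+\sin(l\phi)V_l'\big),\qquad q=(q_\alpha,q_\beta)=\tfrac12\,d\bar\omega(v,\dot v).$$
The mean of $q$ over $\phi$ is $\bar q$. Since $\bar\omega|_{\ker d\theta}$ is surjective, there is a smooth field $v_2(x,\phi)\in\ker d\theta$, with mean zero in $\phi$, such that
$$q_\alpha-\bar\alpha(\dot v_2)=\bar q_\alpha,\qquad q_\beta+\bar\beta(\dot v_2)=\bar q_\beta .\tag{2}$$

**Step 3: the corrugation.** Let $\varepsilon\to0$ and put $w=\varepsilon^{1/100}$. Implied constants below do not depend on $\varepsilon$.

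Choose a smooth $\chi:O\to[0,1]$ that equals $1$ on $P_w=\operatorname{supp}a\cap\{r\le w\}$, is supported in the $w$-neighborhood of $P_w$, and satisfies $\|\chi\|_{C^p}=O(w^{-p})$. For small $\varepsilon$, its support lies in $O''\cap\{r\le3w\}$.

Let $Y(x,\phi)$ be the mean-zero solution of
$$\dot Y=\varepsilon\chi v+\varepsilon^2\chi^2v_2 .$$
Put $\gamma(x)=(x,\varepsilon^{-2}\theta(x))\in O\times S^1$ and $\tilde Y=\varepsilon^2\,Y\circ\gamma$. The vector field
$$W=\partial_1\tilde Y-(\operatorname{div}\tilde Y)\,e_1$$
is divergence free and supported in $\operatorname{supp}\chi$. Since $d\theta(Y)=0$, it is $\gamma$-related to the field
$$\hat W=\dot Y-(\operatorname{div}_xY)\,\partial_\phi+\varepsilon^2\big(\partial_1Y-(\operatorname{div}_xY)\,e_1\big)$$
on $O\times S^1$. We have $\|\hat W\|_{C^3}=O(\varepsilon w^{-4})$ and $|W|=O(\varepsilon)$.

Let $k=\exp W$ be the time-one map. Then $k^{\pm1}=\mathrm{pr}_O\circ\exp(\pm\hat W)\circ\gamma$, so $\|Dk^{\pm1}\|=O(\varepsilon^{-2})$.

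Regard $\bar\omega$ as a form on $O'\times S^1$, and write $\mathscr L$ for the Lie derivative along $\hat W$. Taylor's formula gives
$$\exp(\pm\hat W)^*\bar\omega=\bar\omega\pm\mathscr L\bar\omega+\tfrac12\mathscr L^2\bar\omega+O(\varepsilon^3w^{-12}).\tag{3}$$
This form differs from $\bar\omega$ by $O(\varepsilon w^{-4})$. We need its $d\phi$-component more accurately, because $\gamma^*d\phi=\varepsilon^{-2}d\theta$.

Since $\bar\omega(v)=0$, Cartan's formula gives
$$\mathscr L\bar\omega=\varepsilon\chi\,\iota_vd\bar\omega+\nu',\qquad\|\nu'\|_{C^1}=O(\varepsilon^2w^{-3}).$$
Any 1-form $\nu$ with $\nu(\partial_\phi)=0$ satisfies $(\mathscr L\nu)(\partial_\phi)=\nu(\partial_\phi\hat W)$. Applying this to $\bar\omega$ and to $\varepsilon\chi\,\iota_vd\bar\omega$, we obtain
$$(\mathscr L\bar\omega)(\partial_\phi)=\varepsilon^2\chi^2\bar\omega(\dot v_2)+O(\varepsilon^3w^{-1}),\qquad \tfrac12(\mathscr L^2\bar\omega)(\partial_\phi)=\varepsilon^2\chi^2q+O(\varepsilon^3w^{-7}).$$
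Pulling (3) back by $\gamma$ yields
$$(k^{\pm1})^*\bar\omega=\bar\omega+\chi^2\big(q\pm\bar\omega(\dot v_2)\big)\,d\theta+O(\varepsilon w^{-12}).$$

On the $k$-invariant set $\operatorname{supp}\chi$, estimate (1) gives $|\omega-\bar\omega|=O(\varepsilon^3)$. Replacing $\bar\omega$ by $\omega$ in $(k^{\pm1})^*\bar\omega-\bar\omega$ therefore costs only $O(\varepsilon)$. By (2), for small $\varepsilon$,
$$|k^*\beta-\beta-\chi^2a\,d\theta|<2\eta_1,\qquad|k_*\alpha-\alpha|<2\eta_1.\tag{4}$$
Replacing $\chi$ by $t\chi$ gives an isotopy from the identity to $k$. It moves points by $O(\varepsilon)$ and satisfies (4) with $t^2\chi^2$ in place of $\chi^2$.

**Step 4: the remainder.** Put $a'=(1-\chi^2)a$. If $x\in\operatorname{supp}a'$, then $r(x)\ge w$, while $|k(x)-x|=O(\varepsilon)<w$. Hence $(x,k(x))\notin Z$, that is,
$$\delta_\alpha(x)+\delta_\beta(k(x))\le j-1 .$$
If $j=0$, this forces $a'=0$. Whenever $a'=0$ we are done.

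Otherwise, note that $\delta_\beta\circ k$ is a depth for $k^*\beta$. The pair $(\ker\alpha,\ker k^*\beta)$ satisfies (R). By (4), $(\alpha,k^*\beta,d\theta)$ is surjective if $\eta_1$ was chosen small enough. By induction, for any $\eta_2>0$ there is an isotopy $l_t$ satisfying the lemma for $(\alpha,k^*\beta,a',\eta_2)$.

Continue our isotopy by $k\circ l_t$. We have $(kl_t)^*\beta=l_t^*k^*\beta$ and $(kl_1)_*\alpha=k_*l_{1*}\alpha$, and also $\chi^2|a|+|a'|=|a|$. All the required estimates follow when $\eta_1$ is small and $\eta_2$ is chosen small after $k$. ∎

## 3. An h-principle for transversality

Every homotopy of distributions, or of nested pairs of distributions, is induced by a path $\Phi_t$ of vector bundle automorphisms with $\Phi_0=I$. We can *cut off* such a path by replacing $\Phi_t(x)$ with $\Phi_{t\rho(x)}(x)$ for a bump function $\rho$.

**Proposition 2.** *Let $(A,B)$ satisfy (R) on an open set $\Omega\subset M$. Let $B_t$ be a homotopy of distributions, constant outside a compact set, with $B_0=B$ and $A+B_t=T\Omega$. For every $\eta>0$ there is an $\eta$-isotopy $h_t$ of $\Omega$ such that $h_t^*B$ is $\eta$-close to $B_t$ for all $t$, and $h_{1*}A$ is $\eta$-close to $A$.*

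*Proof.* We may assume $B\ne T\Omega$. Then (R) implies $A\cap B_t\neq0$. We first break the homotopy into elementary moves.

Fix $t_0$ and a point $x$. Choose coordinates $(y,z)$ near $x$ in which the volume is constant, $B_{t_0}(x)=\ker dz$, and every $dy_i$ is nonzero on $(A\cap B_{t_0})(x)$. On a small closed ball, write $A=\ker\alpha$ with $\alpha$ tame and surjective. On this ball, every distribution close to $B_{t_0}$ is the kernel of a unique *normalized* form $\beta=dz-\sum b_i\,dy_i$, and each $(\alpha,\beta,dy_i)$ is surjective.

Cover the support of the homotopy by the interiors of finitely many such balls, with a subordinate partition of unity $\rho_1,\dots,\rho_p$. For $t',t''$ near $t_0$, pass from $B_{t'}$ to $B_{t''}$ through the distributions
$$x\mapsto B_{t'+(t''-t')(\rho_1+\dots+\rho_l)(x)}(x),\qquad l=0,\dots,p.$$
Consecutive ones differ inside a single ball. In that ball, change the coefficients $b_i$ one at a time.

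By compactness of $[0,1]$, we obtain a finite sequence of distributions from $B_0$ to $B_1$ that follows the homotopy as closely as we wish. Each move replaces a normalized $\beta$ by $\beta+a\,dy_i$ in one of finitely many fixed charts, where $a$ is compactly supported and as small as we wish. Fix such a sequence.

We realize the moves in order. Suppose $h$ has been constructed, and $h^*B$ is close to the current term of the sequence. Apply Lemma 1 to $\alpha$, the normalized form of $h^*B$, the function $a$ and $\theta=y_i$. Continue the isotopy by $h\circ k_t$.

The distance from $(hk_1)^*B$ to the next term tends to zero with the previous error and the tolerance in Lemma 1. Since the sequence is finite, admissible errors can be fixed in advance by backward induction. The intermediate distributions $(hk_t)^*B$ stay close to the homotopy because $a$ is small. Finally, the tolerance can be decreased after $h$ is known, so $(hk_1)_*A=h_*k_{1*}A$ is as close to $h_*A$ as we wish, and $hk_t$ is as $C^0$-close to $h$ as we wish. Reparametrizing time completes the proof. ∎

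An *unstable flag* is a pair of distributions $U\subset B$ with $U$ of rank $u$ and $B$ of corank $s$. It is *good* if $B$ is tame with curvature rank at least $2u+8$.

A *stable flag* is a pair $S\subset A$ with $S$ of rank $s$ and $A$ of corank $u$. It is *good* if $A$ is tame with curvature rank exactly $4$.

The two flags are *opposite* if $U\oplus A=S\oplus B=TM$. In that case $S\oplus(A\cap B)\oplus U$ is a splitting. Two splittings with homotopic unstable flags are homotopic, because the choices of complements form affine spaces.

**Proposition 3.** *Let $(U,B)$ and $(S,A)$ be good flags on an open set $\Omega\subset M$. Suppose that one of them is homotopic to a flag opposite to the other. For every compact $K\subset\Omega$ and every $\eta>0$, there is an $\eta$-isotopy of $\Omega$ whose final map $h$ makes $h_*(U,B)$ opposite to $(S,A)$ on $K$.*

*Proof.* Choose compact sets with $K\subset\operatorname{int}K_2$, $K_2\subset\operatorname{int}K_1$ and $K_1\subset\Omega$. By hypothesis, after cutting off, there is a compactly supported path $\Phi_t$ such that $\Phi_1(S,A)$ is opposite to $(U,B)$ on $K_1$.

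Apply Proposition 2 to the pair $(T\Omega,A)$ and the homotopy $\Phi_tA$. We get a small isotopy $h_t$ with $h_t^*A$ close to $\Phi_tA$. After a small correction of $\Phi_t$, which preserves oppositeness on $K_1$, we may assume $\Phi_tA=h_t^*A$. Put $(S',A')=h_1^*(S,A)$. Then $U\oplus A'=T\Omega$ on $K_1$. If $s=0$, take $h=h_1$.

Otherwise, consider the subbundles $\Phi_1\Phi_t^{-1}(h_t^*S)$ of $A'$. They form a homotopy from $\Phi_1S$ to $S'$. So there is a path $\Psi_t$ of automorphisms of $T\Omega$ that preserve $A'$, with $\Psi_0=I$ and $\Psi_1\Phi_1S=S'$. On $K_1$,
$$A'+\Psi_tB=T\Omega,\qquad S'\oplus\Psi_1B=T\Omega .$$

Cut off $\Psi_t$ inside $\operatorname{int}K_1$, leaving it unchanged on $K_2$. Apply Proposition 2 to $(A',B)$ on $\operatorname{int}K_1$. It gives a small isotopy $k_t$ with $k_1^*B$ close to $\Psi_1B$ and $k_{1*}A'$ close to $A'$.

The first property gives $S'\oplus k_1^*B=T\Omega$ on $K_2$. The second gives $U\oplus k_{1*}A'=T\Omega$ on $K_1$, or equivalently $k_1^*U\oplus A'=T\Omega$ there. Thus $k_1^*(U,B)$ is opposite to $h_1^*(S,A)$ on $K_2$. Take $h=h_1k_1^{-1}$, and note that $h_1(K_2)\supset K$ when $h_1$ is close enough to the identity. ∎

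## 4. The model and its slowdown

From now on, $n\ge100(s+u)$.

**Lemma 4.** *There is a closed connected parallelizable manifold $\Sigma$ of dimension $m$, with $4m+1\le n$, carrying a smooth volume-preserving flow $\psi_t$ and a smooth invariant splitting of type $(s,u)$ such that:*

1. *$E^s$ and $E^u$ are trivial bundles, and the flow is tangent to $E^c$;*
2. *for $t\ge0$, the norms $\|D\psi_t|E^s\|$ and $\|D\psi_{-t}|E^u\|$ are at most $Ce^{-2t}$, and $\|D\psi_{\pm t}|E^c\|\le Ce^t$;*
3. *the flags $(E^u,E^{cu})$ and $(E^s,E^{cs})$ are good.*

*Proof.* Let $\mathfrak n(k,p)$ be the two-step nilpotent Lie algebra with basis $x_1,\dots,x_p$, $y_1,\dots,y_{p+k-1}$, $z_1,\dots,z_k$, whose only nonzero brackets are given by
$$[x_j,y_{j+i-1}]=z_i\qquad(1\le j\le p,\ 1\le i\le k).$$
Its dimension is $2p+2k-1$. For a nonzero functional $\lambda$ on the span of the $z_i$, the rows of the matrix $(\lambda[x_j,y_l])$ are $p$ successive shifts of a nonzero vector. They are independent, so $\lambda[\cdot,\cdot]$ has rank $2p$.

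Put $\mathfrak n_+=\mathfrak n(u,2)$. Put $\mathfrak n_-=\mathfrak n(s,u+4)$ if $s\ge1$, and $\mathfrak n_-=0$ if $s=0$.

Let $\zeta>1$ be the real root of $\zeta^3=\zeta+1$. It is a unit, and its two complex conjugates have modulus $\zeta^{-1/2}$. The ring $\mathbb Z[\zeta]$ is a lattice in $\mathbb R\oplus\mathbb C$. Give $(\mathfrak n_+\oplus\mathfrak n_-)\otimes_{\mathbb R}(\mathbb R\oplus\mathbb C)$ the group law $X+Y+\frac12[X,Y]$. The $\mathbb Z[\zeta]$-span of the vectors $x_j$, $y_l$, $z_i/2$ is a cocompact lattice.

On the summand coming from $\mathfrak n_\pm$, multiply the $x_j,y_l$ by $\zeta^{\pm1}$ and the $z_i$ by $\zeta^{\pm2}$. This is a semisimple automorphism of determinant $1$ that preserves the lattice. Let $\psi_t$ be the suspension flow of the induced nilmanifold automorphism, with roof $\log\zeta$. The mapping torus $\Sigma$ is parallelizable, since in a left-invariant frame the derivative of the automorphism is a constant matrix of positive determinant.

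Let $E^u$ and $E^s$ be spanned by the $z_i$ in $\mathfrak n_+\otimes\mathbb R$ and $\mathfrak n_-\otimes\mathbb R$ respectively. Their eigenvalues are $\zeta^2$ and $\zeta^{-2}$. All other eigenvalues have modulus in $[\zeta^{-1},\zeta]$. Let $E^c$ be the sum of the corresponding invariant subspaces and the flow direction. This gives (1) and (2).

A left-invariant form satisfies $d\lambda=-\lambda[\cdot,\cdot]$. So $E^{cs}$ has curvature rank $4$ and $E^{cu}$ has curvature rank $2u+8$, which is (3).

Finally, $m=12u+6s+31$ if $s\ge1$, and $m=6u+10$ if $s=0$. In both cases $4m+1\le100(s+u)$. ∎

A *tube* is an open embedding of $\Sigma\times\mathbb R^{n-m}$ into an open subset of $M$ diffeomorphic to $\mathbb R^n$. We write its points as $(p,r)$, and call the sets $\Sigma\times\{r\}$ its *fibers*. We require the volume of $M$ to have the form $\mathrm{vol}_\Sigma\times\rho(r)\,dr$. By Moser's theorem with parameters, this can always be arranged by reparametrizing each fiber.

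A *layer* is a finite family of disjoint tubes. Its *core* $K$ is the union of the sets $\{|r|\le1\}$. The tubes carry the *model splitting*, obtained by adding $\mathbb R^{n-m}$ to $E^c$. Its flags are good.

Given a layer, fix $\tau:M\to[0,\infty]$ with the following properties. In the tubes it depends only on $|r|$. It equals $\infty$ on $K$, is finite and smooth off $K$, and equals $1/(|r|-1)$ just outside $K$. It vanishes for $|r|\ge2$ and outside the tubes.

Put $\tau_N=\kappa_N\circ\tau$, where $\kappa_N$ is smooth, $0\le\kappa_N'\le1$, $\kappa_N(t)=t$ for $t\le N-1$, and $\kappa_N(t)=N$ for $t\ge N+1$. Then $\tau_N$ is smooth, and $|d\tau_N|\le C(1+\tau_N)^2$. Define
$$G_N(p,r)=(\psi_{\tau_N(r)}(p),r),$$
extended by the identity outside the tubes. Replacing $\tau_N$ by $t\tau_N$ gives a volume-preserving isotopy from the identity to $G_N$ that preserves each fiber.

If $X$ generates the flow, then
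$$DG_N(v,\xi)=(D\psi_{\tau_N}v+d\tau_N(\xi)X,\ \xi).$$
Hence $G_N$ preserves the model splitting. On $\{|r|\le2\}$, with $C$ independent of $N$,
$$\|DG_N|E^s\|,\ \|DG_N^{-1}|E^u\|\le Ce^{-2\tau_N},\qquad\|DG_N^{\pm1}|E^c\|\le Ce^{\tau_N}.\tag{5}$$
Using $\tau$ in place of $\tau_N$ defines a diffeomorphism $G$ of $M\setminus K$.

**Lemma 5.** *Let $(U,B)$ be an unstable flag on $M$ that is opposite to $(E^s,E^{cs})$ on $K$. Define $G_*(U,B)$ to be the push-forward by $G$ off $K$, and $(E^u,E^{cu})$ on $K$. Let $(U_N,B_N)\to(U,B)$.*

1. *The flag $G_*(U,B)$ is continuous, and $G_{N*}(U_N,B_N)\to G_*(U,B)$.*
2. *If $B$ is tame, then $G_*B$ is tame and has the 1-jet of $E^{cu}$ at each point of $K$.*
3. *There is $c>0$ such that, for large $N$,*
$$|DG_Nv|\ge ce^{2\tau_N}|v|\quad(v\in U_N),\qquad|DG_Nv|\ge ce^{-\tau_N}|v|\quad(v\in B_N).$$

*The symmetric statements hold for $G_N^{-1}$ and a stable flag $(S,A)$ opposite to $(E^u,E^{cu})$ on $K$. We denote the limit in that case by $G^*(S,A)$.*

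*Proof.* The sets $\{\tau\ge T\}$ are invariant compact neighborhoods of $K$ that shrink to $K$. Fix a large $T_0$. On $\{\tau\ge T_0\}$, for large $N$, the distributions $U_N$ and $B_N$ are graphs of uniformly bounded maps $E^u\to E^{cs}$ and $E^{cu}\to E^s$. By (5), their images are graphs of maps of norm at most $Ce^{-\tau_N}$. Likewise, $G_*(U,B)$ is within $Ce^{-\tau}$ of $(E^u,E^{cu})$. On the compact set $\{\tau\le T\}$ we have $G_N=G$ for $N\ge T+1$. Taking $T$ large and then $N$ large proves (1).

For (2), take a depth $\delta$ for $B$. Use the depth $\delta\circ G^{-1}$ off $K$ and $1+\max\delta$ on $K$. At points of $K$, use $E^{cu}$ as the smooth approximant. The error $Ce^{-1/(|r|-1)}$ vanishes to infinite order along $K$.

For (3), on $\{\tau\ge T_0\}$ apply (5) to the $E^u$-component, respectively the $E^{cu}$-component, of $v$. This component has norm comparable to $|v|$. On $\{\tau\le T_0\}$, the map $G_N$ is independent of $N$ for large $N$. ∎

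## 5. Arranging the layers

For a layer with core $K$, let $R\subset M\times M$ consist of the diagonal and all pairs lying in a common fiber with $|r|\le2$. Let $R'=\{(x,y)\in R:x\notin\operatorname{int}K\}$. Both relations are compact, and the graph of every $G_N$ lies in $R$.

For layers numbered $1,\dots,L$, a *chain* is a sequence $x_0,\dots,x_L$ with $(x_{j-1},x_j)\in R_j$ for all $j$. It *misses* layer $j$ if $(x_{j-1},x_j)\in R_j'$.

**Lemma 6.** *For every $L$ there are $L$ layers, with tubes of arbitrarily small diameter, such that every chain misses at most $n$ layers. This remains true when each layer is moved by a diffeomorphism sufficiently $C^0$-close to the identity.*

*Proof.* Take a fine smooth triangulation with skeleta $M^d$. A *system* is a sequence of open sets
$$\emptyset=O^{-1}\subset O^0\subset\dots\subset O^n=M,\qquad O^d\supset M^d .$$
We claim that for every system there is a layer with
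$$R(M^d)\subset O^d,\qquad R'(M^d)\subset O^{d-1}\qquad(0\le d\le n).\tag{6}$$

For each open $d$-simplex $\sigma$, the compact set $\sigma\setminus O^{d-1}$ lies in the interior of a closed disc in $\sigma$. These discs are pairwise disjoint. Thin tubular neighborhoods of their interiors give disjoint small charts $Q_\sigma\cong\mathbb R^{n-d}\times\mathbb R^d$. Writing $y$ for the second coordinate, we can arrange that
$$Q_\sigma\subset O^d,\qquad \sigma\setminus O^{d-1}\subset Q_\sigma\cap M^d=0\times\mathbb R^d\subset\sigma,\qquad\{|y|\ge1\}\subset O^{d-1}.$$

If $e\ge2m+1$, then $\Sigma$ embeds in $\mathbb R^e$. Its normal bundle is stably trivial of rank greater than $m$, hence trivial. So $\Sigma\times\mathbb R^{e-m}$ embeds as an open subset of $\mathbb R^e$, with the origin in $\Sigma\times0$. Since $n\ge4m+1$, one of the following two constructions places a tube in $Q_\sigma$.

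- If $n-d\ge2m+1$, embed $\Sigma\times\mathbb R^{n-d-m}$ in the first factor in this way, and multiply by $\mathbb R^d$. The coordinate $y$ is constant on fibers. The point $(0,y)$ lies in the interior of the core exactly when $|y|<1$.
- If $d\ge2m+1$, embed $\Sigma\times\mathbb R^{d-m}$ in the second factor, scaled so that $\Sigma\times\{|r|<1\}$ contains the unit ball, and multiply by $\mathbb R^{n-d}$. Every fiber that meets $0\times\mathbb R^d$ lies in it. Such a fiber avoids $\{|y|<1\}$ unless it lies in the interior of the core.

In both cases $R'(0\times\mathbb R^d)\subset\{|y|\ge1\}\subset O^{d-1}$.

Now let $x\in M^d$. If $x\in Q_\sigma$ with $\dim\sigma=d$, we have just verified (6) at $x$. If $x\in Q_\sigma$ with $\dim\sigma<d$, then $R(x)\subset Q_\sigma\subset O^{d-1}$. The case $\dim\sigma>d$ cannot occur. If $x$ lies in no chart, then $R(x)=\{x\}\subset O^{d-1}$. This proves the claim.

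By (6) and compactness of the relations, the sets
$$\tilde O^d=\{x:R(x)\subset O^d,\ R'(x)\subset O^{d-1}\}\qquad(0\le d\le n)$$
form a system. Start from any system $O_L$. Working backward, choose layer $j$ for the system $O_j$, and put $O_{j-1}=\tilde O_j$.

Along a chain, let $d_j$ be the least $d$ with $x_j\in O^d_j$. This sequence lies in $[0,n]$, never increases, and drops at each miss. So there are at most $n$ misses.

The last assertion follows by compactness. Chains with $n+1$ misses for smaller and smaller perturbations would accumulate on such a chain for the original layers. ∎

## 6. Proof of Theorem A

Take $L=3n$ layers as in Lemma 6, with tubes of diameter less than $\eta/(2L)$. Denote their cores by $K_j$, and their maps by $G_{j,N}$ and $G_j$. We will move each layer once, within the tolerance of Lemma 6. Every choice in Steps 1–3 is independent of $N$.

### Step 1: unstable flags

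There is a smooth good flag $(U_0,B_0)$ close to the unstable flag of $\mathcal E$. For $s=0$ this is clear. For $s\ge1$, note that curvature depends submersively on the 1-jet of a distribution. The 2-forms on $\mathbb R^{n-s}$ of rank at most $2u+6$ have codimension $\binom{n-s-2u-6}{2}$. So the bad 1-jets form a stratified set of codimension at least
$$\binom{n-s-2u-6}{2}-(s-1)>n .$$
Thom's transversality theorem provides $B_0$, and we choose $U_0\subset B_0$ by projection and smoothing.

Suppose a good flag $(U_{j-1},B_{j-1})$ has been constructed. Consider a tube of layer $j$, contained in a chart $Q\cong\mathbb R^n$. In this chart, stable flags are maps to a connected flag manifold.

The flag $(B_{j-1}^\perp,U_{j-1}^\perp)$ is opposite to $(U_{j-1},B_{j-1})$. It is null-homotopic on the tube because it extends over $Q$. The model flag $(E^s,E^{cs})$ is null-homotopic too. Indeed, $E^s$ and $(E^{cs})^\perp\cong E^u$ are trivial, so this flag lifts to the Stiefel manifold of $(s+u)$-frames in $\mathbb R^n$. That manifold is $(n-s-u-1)$-connected, and $m\le n-s-u-1$.

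Proposition 3, applied in each tube, therefore gives an arbitrarily $C^0$-small volume-preserving $h_j$ such that $h_{j*}(U_{j-1},B_{j-1})$ is opposite to the model stable flag on the core. Replace layer $j$ by its image under $h_j^{-1}$. Now $(U_{j-1},B_{j-1})$ itself is opposite to the model stable flag on $K_j$. Define
$$(U_j,B_j)=G_{j*}(U_{j-1},B_{j-1}).$$
This flag is good by Lemma 5(2), so the induction continues up to $j=L$.

Put $F_N=G_{L,N}\circ\dots\circ G_{1,N}$. This is the final map of an $\eta/2$-isotopy. Lemma 5(1) gives
$$F_{N*}(U_0,B_0)\to(U_L,B_L).\tag{7}$$
In particular, $(U_L,B_L)$ is homotopic to $(U_0,B_0)$.

### Step 2: stable flags

Choose a smooth stable flag $(S_L,A_L)$ opposite to $(U_L,B_L)$. Suppose $(S_j,A_j)$ is opposite to $(U_j,B_j)$. The latter is the model unstable flag on $K_j$, so we may define
$$(S_{j-1},A_{j-1})=G_j^*(S_j,A_j).$$
This flag is opposite to $(U_{j-1},B_{j-1})$. Off $K_j$, this holds because $G_j$ is a diffeomorphism there. On $K_j$, it was arranged in Step 1.

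By Lemma 5, $A_0$ is tame, and
$$F_N^*(S_L,A_L)\to(S_0,A_0).\tag{8}$$

The flag $(S_0,A_0)$ is good. To see this, take any $x$ and apply $G_1,G_2,\dots$ until the current point lies in the core of the next layer. This must happen, by Lemma 6, because $L>n$. The maps applied so far form a local diffeomorphism. By Lemma 5(2), it identifies the 1-jet of $A_0$ at $x$ with a 1-jet of the model bundle $E^{cs}$.

### Step 3: closing up

By the hypothesis on $f_0$ and Step 1, the good flag $f_{0*}(U_L,B_L)$ is homotopic to $(U_0,B_0)$, which is opposite to $(S_0,A_0)$. Apply Proposition 3 with $K=\Omega=M$. We obtain the final map $h$ of an $\eta/2$-isotopy such that, for $g=h\circ f_0$,
$$g_*(U_L,B_L)\ \text{ is opposite to }\ (S_0,A_0).\tag{9}$$
Set $f_N=F_N\circ g$. The map $F_N\circ h$ is the final map of an $\eta$-isotopy. It remains to show that $f_N$ has the required properties for large $N$.

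### Step 4: partial hyperbolicity

The successive images $x_j=G_{j,N}(x_{j-1})$ of any point form a chain. By Lemma 6,
$$2nN\le\sum_{j=1}^L\tau_{j,N}(x_{j-1})\le3nN .$$
Apply Lemma 5(3) to the successive images of $U_0$, and its symmetric version to the successive preimages of $A_L$. With constants independent of $N$, we get
$$|DF_Nv|\ge ce^{4nN}|v|\quad(v\in U_0),\qquad|DF_Nv|\le Ce^{3nN}|v|\quad(v\in F_N^*A_L).\tag{10}$$
The map $DF_N$ carries $U_0\oplus F_N^*A_L$ to $F_{N*}U_0\oplus A_L$. By (7) and (8), these decompositions converge to $U_0\oplus A_0$ and $U_L\oplus A_L$. Their angles are therefore bounded below.

By (9), $TM=U_L\oplus g^*A_0$. Fix arbitrarily narrow closed cone fields $\mathcal C^u$ about $U_L$ and $\mathcal C^{cs}$ about $g^*A_0$.

Let $v\in\mathcal C^u$ be a unit vector. In the decomposition $U_0\oplus F_N^*A_L$, the vector $Dg\,v$ has bounded components, and its first component is bounded away from zero. By (10), $|Df_Nv|\ge ce^{4nN}$, and the angle between $Df_Nv$ and $U_L$ tends uniformly to zero.

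Let $v\in\mathcal C^{cs}$ be a unit vector. In the decomposition $F_{N*}U_0\oplus A_L$, its second component is bounded away from zero. By (10), $|Df_N^{-1}v|\ge ce^{-3nN}$, and the angle between $Df_N^{-1}v$ and $g^*A_0$ tends uniformly to zero.

So for large $N$ the two cone fields are strictly invariant under $Df_N$ and $Df_N^{-1}$ respectively. The cone criterion for dominated splittings [BDV, Appendix B] gives a continuous invariant decomposition $TM=E^{cs}_N\oplus E^u_N$ with
$$E^u_N\to U_L,\quad E^{cs}_N\to g^*A_0,\quad\|Df_N^{-1}|E^u_N\|\le Ce^{-4nN},\quad\|Df_N|E^{cs}_N\|\le Ce^{3nN}.$$
If $s=0$, this is the required splitting.

If $s\ge1$, apply the same argument to $gf_N^{-1}g^{-1}=F_N^{-1}g^{-1}$, with $S_L$ and $B_0$ in place of $U_0$ and $A_L$. Conjugating back gives an invariant decomposition $TM=E^s_N\oplus E^{cu}_N$ with
$$E^s_N\to g^*S_0,\quad E^{cu}_N\to B_L,\quad\|Df_N|E^s_N\|\le Ce^{-4nN},\quad\|Df_N^{-1}|E^{cu}_N\|\le Ce^{3nN}.$$
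Vectors outside $E^{cs}_N$ grow under forward iteration, so $E^s_N\subset E^{cs}_N$. Similarly $E^u_N\subset E^{cu}_N$.

Put $E^c_N=E^{cs}_N\cap E^{cu}_N$. The displayed bounds show that, for large $N$, $f_N$ is absolutely partially hyperbolic with splitting $E^s_N\oplus E^c_N\oplus E^u_N$. Its unstable flag is close to $(U_L,B_L)$, so the splitting is homotopic to $\mathcal E$.

### Step 5: robust nonintegrability

The bundles $E^{cs}_N$, $E^{cu}_N$ and $E^c_N$ converge to $g^*A_0$, $B_L$ and $g^*A_0\cap B_L$. A tame distribution is smooth wherever its depth is locally constant, and this is an open dense set. So all three limits are smooth near some point $x$.

The first limit has nonzero curvature at $x$. If $s\ge1$, so do the other two, because a curvature form of $B_L$ keeps rank at least $8$ on a subspace of codimension $u$. If $s=0$, the third limit equals the first.

Let $D$ be one of these limits with nonzero curvature. We claim that no distribution sufficiently close to $D$ is tangent to a foliation with $C^1$ leaves. Suppose instead that $D_i\to D$ are tangent to such foliations. In coordinates at $x$, write $D_i$ and $D$ as graphs of linear maps $b_i(y,z)\to b(y,z)$.

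Leaves are complete, so the leaf of $D_i$ through $x$ contains the graph of a function $\varphi_i$ over a disc independent of $i$. It satisfies $D\varphi_i=b_i(y,\varphi_i)$. By Arzelà–Ascoli, a subsequence converges to a solution of $D\varphi=b(y,\varphi)$. This solution is smooth, and its graph is an integral manifold of $D$ through $x$. The curvature of $D$ then vanishes at $x$, a contradiction.

The invariant bundles of a partially hyperbolic diffeomorphism vary continuously with the map in the $C^1$ topology. So for large $N$ the claim applies to $f_N$ and to all its sufficiently small $C^1$ perturbations. This completes the proof of Theorem A. ∎
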